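\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{quest}[thm]{Question}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title[Differential forms on Alexandrov spaces]{Principal symbol and the spectrum of differential forms on Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the eigenvalues of the Hodge Laplacian, in every degree, are continuous under non-collapsed convergence of manifolds with sectional curvature bounded below. On the limit spaces, and on all compact Alexandrov spaces of dimension at most four, we show that the spectrum is discrete and construct a principal symbol as a $\ast$-homomorphism of $C^{\ast}$-algebras. We also prove Weyl's law and Connes Trace Theorem for differential forms on these spaces.
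\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is spectral geometry under a lower curvature bound. For functions, the theory is well developed. The Laplacian of a compact Alexandrov space has discrete spectrum \cite{KMS}, its eigenvalues are continuous under non-collapsed Gromov--Hausdorff convergence \cite{CC,Shioya}, and they satisfy Weyl's law \cite{AHT,ZZ}. Much less is known for differential forms. In dimension $n$, a lower bound on the sectional curvature does not control the Bochner formula in degrees $2\leq p\leq n-2$. Moreover, an Alexandrov space carries no pseudodifferential calculus.

Kordyukov, Sukochev and Zanin \cite{KSZ} showed that, on a smooth compact manifold, the principal symbol does not require such a calculus. They generate a $C^{\ast}$-algebra from multiplication operators and Fourier multipliers, and treat the symbol as a $\ast$-homomorphism. This homomorphism is defined locally and then patched, and Connes Trace Theorem \cite{Connes} is obtained for the whole algebra. Theorem \ref{symbol thm} follows them in treating the symbol as a $\ast$-homomorphism, here on Alexandrov spaces. The operator to be studied was introduced by Lott \cite{Lott18}.

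\begin{defi}\label{laplacian def}
Let $X$ be a compact Alexandrov space (with curvature bounded below) of dimension $n\geq2$, equipped with its Hausdorff measure. A Lipschitz form is a finite sum of forms $f_0\,df_1\wedge\dots\wedge df_p$ with Lipschitz functions $f_i$. Let $d$ be the closure in $L_2(X,\Lambda)=\bigoplus_pL_2(X,\Lambda^p)$ of the exterior derivative on Lipschitz forms. Set $D=d+d^{\ast}$ and $\Delta=D^2$, and let $\Delta_p$ be the restriction of $\Delta$ to $p$-forms.
\end{defi}

On a closed Riemannian manifold, $\Delta$ is the usual Hodge Laplacian.

\begin{quest}\label{main question}
Is the spectrum of $\Delta_p$ discrete? When Riemannian manifolds with sectional curvature at least $-1$ converge to $X$ without collapse, do their eigenvalues on $p$-forms converge to those of $X$? Does Weyl's law hold on $X$?
\end{quest}

Lott \cite{Lott18} proved discreteness under a local bi-Lipschitz assumption on $X$, which is conjectured always to hold. As far as we know, all three parts of Question \ref{main question} were otherwise open for $2\leq p\leq n-2$, even for limits of Riemannian manifolds. We answer them for all such limits. Our only hypothesis is homological.

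Double $X$ along its boundary, if there is one. If the result is not orientable, pass to its ramified orientation cover \cite{HS}. This gives an orientable Alexandrov space $\hat X$ without boundary, and $X=\hat X/\Gamma$ for a group $\Gamma$ of at most four isometries.

\begin{defi}
We call $X$ admissible if $\hat X$ is a homology manifold, that is, if $H_{\ast}(\hat X,\hat X\setminus\{x\};\R)\cong H_{\ast}(\R^n,\R^n\setminus\{0\};\R)$ for every $x\in\hat X$.
\end{defi}

Non-collapsed limits of closed Riemannian manifolds with sectional curvature at least $-1$ are admissible. So is every compact Alexandrov space of dimension at most $4$ (Lemma \ref{examples lemma}).

\begin{thm}\label{hodge thm}
If $X$ is admissible, then $\Delta$ has compact resolvent and $\ker\Delta_p\cong H^p(X;\mathbb{C})$.
\end{thm}

Let $\lambda_0^p(X)\leq\lambda_1^p(X)\leq\cdots$ be the eigenvalues of $\Delta_p$, repeated according to multiplicity.

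\begin{thm}\label{continuity thm}
Let $X_j$ be closed Riemannian $n$-manifolds with sectional curvature at least $-1$. More generally, let them be compact $n$-dimensional Alexandrov spaces of curvature at least $-1$ which are homology manifolds. If $X_j$ converge in the Gromov--Hausdorff sense to a compact space $X$ of dimension $n$, then
\[\lim_{j\to\infty}\lambda_k^p(X_j)=\lambda_k^p(X),\quad 0\leq p\leq n,\quad k\geq0.\]
\end{thm}

Sectional curvature cannot be replaced here by Ricci curvature. Indeed, Ricci-flat K3 surfaces have $b_2=22$ and converge without collapse to $\mathbb{T}^4/\{\pm1\}$, which has $b_2=6$.

We now describe the symbol. For $a\in L_{\infty}(X,\End\Lambda)$, let $M_a$ be the corresponding multiplication operator. For a covector $\xi$, let $e(\xi)$ be exterior multiplication by $\xi$, and set $\cl(\xi)=i(e(\xi)-e(\xi)^{\ast})$.

\begin{defi}
Consider the $C^{\ast}$-algebra of bounded families $T=(T_{\eps})_{0<\eps\leq1}$ of operators on $L_2(X,\Lambda)$. Let $\Pi_X$ be its $C^{\ast}$-subalgebra generated by the constant families $M_a$ and by the families $g(\eps D)$, $g\in C_0(\R)$.
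\end{defi}

\begin{thm}\label{symbol thm}
If $X$ is admissible, then there is a unique $\ast$-homomorphism $\sym:\Pi_X\to L_{\infty}(T^{\ast}X,\End\Lambda)$ such that
\[\sym(M_a)(x,\xi)=a(x),\quad \sym(g(\eps D))(x,\xi)=g(\cl(\xi)).\]
If $T\in\Pi_X$ and $g$ is continuous with $g(t)=O(|t|^{-n-1})$ at infinity, then
\begin{equation}\label{trace eq}
\lim_{\eps\to0}\eps^n\Tr\big(T_{\eps}g(\eps D)\big)=(2\pi)^{-n}\int_{T^{\ast}X}\tr\big(\sym(T)g(\cl(\xi))\big)\,dx\,d\xi.
\end{equation}
\end{thm}

In particular, $\sym(T)=0$ exactly when $\eps^{n/2}\|T_{\eps}e^{-\eps^2\Delta}\|_2\to0$. Such families play the role of the compact operators in \cite{KSZ}. Let $w_n$ be the volume of the unit ball in $\R^n$ divided by $(2\pi)^n$.

\begin{thm}\label{weyl thm}
If $X$ is admissible, then
\[\#\{k:\lambda_k^p(X)\leq\lambda\}\sim\binom{n}{p}w_n\Vol(X)\lambda^{n/2},\quad\lambda\to\infty.\]
For every $a\in L_{\infty}(X,\End\Lambda)$ and every continuous normalised trace $\varphi$ on $\mathcal{L}_{1,\infty}$,
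\[\varphi\big(M_a(1+\Delta)^{-n/2}\big)=w_n\int_X\tr a(x)\,dx.\]
\end{thm}

Let us place these results among earlier ones. Hodge theory on Lipschitz manifolds is due to Teleman \cite{Teleman}. Weyl asymptotics in that setting, for the Maxwell operator, are due to Demchenko and Filonov \cite{DF}. Both works use bi-Lipschitz charts at every point. Eigenvalues on forms were studied under two-sided sectional curvature bounds in \cite{ColboisCourtois,Lott02}. Honda \cite{Honda} proved spectral convergence for $1$-forms under a two-sided Ricci bound without collapse. Recent eigenvalue estimates for smooth manifolds appear in \cite{BMT}, and a refinement of the smooth trace theorem of \cite{KSZ} appears in \cite{Ponge}. Our results differ from these in three respects: (a) all degrees are treated, (b) curvature is bounded only from below, and (c) no chart is needed at a singular point.

We do not settle discreteness for non-admissible spaces, which exist in dimensions $n\geq5$. There, by \cite{Lott18}, the kernel is expected to be intersection homology, and our argument does not apply.

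The estimate which makes the symbol construction possible is a homotopy formula, Theorem \ref{homotopy thm}. The idea of deriving an analytic inequality from quantitative topology is due to Semmes \cite{Semmes}, who treated functions. We combine it with Whitney forms \cite{Whitney}, whose use in spectral problems goes back to Dodziuk \cite{Dodziuk}. Our treatment of varying Hilbert spaces follows \cite{KS}. Blow-up at regular points was used for the scalar Weyl law in \cite{AHT,ZZ}.

The text is arranged as follows. Section \ref{prelim section} contains background material. The homotopy formula is proved in Section \ref{homotopy section}, using a topological lemma established in Appendix \ref{appendix section}. Theorem \ref{hodge thm} is proved in Section \ref{hodge section}. Section \ref{limit section} studies $D$ under Gromov--Hausdorff limits and proves Theorem \ref{continuity thm}. Applied to tangent cones, its results give Theorem \ref{symbol thm} in Section \ref{symbol section}. Theorem \ref{weyl thm} is deduced in Section \ref{weyl section}.

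\section{Preliminaries and notations}\label{prelim section}

We write $|xy|$ for the distance, $\rho_a(x)=|ax|$, and $B(x,r)$ for an open ball. The space $\eps^{-1}X$ is $X$ with distances multiplied by $\eps^{-1}$.

\subsection{Traces on $\mathcal{L}_{1,\infty}$}

Let $\mu(k,T)$, $k\geq0$, be the singular values of $T$. The ideal $\mathcal{L}_{1,\infty}$ is defined by $\mu(k,T)=O(1/k)$. A trace on it is a unitarily invariant linear functional. It is normalised if its value on $\diag(1/(k+1))$ is $1$. Continuous traces vanish on operators with $\mu(k,T)=o(1/k)$. The next fact follows from the results of \cite[Section 5]{KLPS} on modulated operators.

\begin{fact}\label{klps fact}
Let $0\leq V\in\mathcal{L}_{1,\infty}$ have an orthonormal eigenbasis $(e_k)$, ordered by decreasing eigenvalues. If $T$ is bounded, then every trace takes the same value on $TV$ and on $\diag(\langle TVe_k,e_k\rangle)$.
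\end{fact}

\subsection{Alexandrov spaces}

A point is regular if its tangent cone $T_xX$ is Euclidean. Let $X^{\ast}$ be the set of $(n,\vartheta)$-strained points, where $\vartheta=\vartheta(n)$ is small. We use the following results of \cite{BGP,OS,Petrunin,Bertrand} and, for the last item, Perelman's theorems \cite{Perelman,Kapovitch}.

\begin{fact}\label{alexandrov fact}
Let $X$ be an $n$-dimensional Alexandrov space.
\begin{enumerate}
\item Regular points form a connected set of full measure, contained in the open set $X^{\ast}$. If $X$ has no boundary, then $X\setminus X^{\ast}$ has Hausdorff dimension at most $n-2$, and the non-manifold points have Hausdorff dimension at most $n-3$.
\item Near each point of $X^{\ast}$, suitable functions $\rho_{a_1},\dots,\rho_{a_n}$ form a bi-Lipschitz chart. Under non-collapsed convergence to $X$, distances to approximating points form uniformly bi-Lipschitz charts on the approximating balls.
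\item A Lipschitz function $f$ has a linear differential $d_xf$ on $T_xX$ for almost every $x$. This identifies the cotangent bundle of $X^{\ast}$ almost everywhere with the Euclidean spaces $T_x^{\ast}X$. Given $a$ and $b$, almost every $x$ is joined to each of them by a unique shortest path, and $\langle d\rho_a,d\rho_b\rangle(x)=\cos\angle axb$.
\item Pointed spaces of curvature at least $-1$ whose unit balls have volume at least $v>0$ form a precompact class. The limits have dimension $n$, and the Hausdorff measures converge weakly. In this class $C^{-1}r^n\leq\Vol B(x,r)\leq Cr^n$ for $r\leq1$.
\item Every point has arbitrarily small neighbourhoods homeomorphic to its tangent cone. If $X_j\to X$ without collapse and with a uniform lower curvature bound, then each ball of $X$ has open embeddings into $X_j$ which are $o(1)$-approximations onto the corresponding balls. If $X$ is compact, then $X_j$ is homeomorphic to $X$ for large $j$.
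\end{enumerate}
\end{fact}

The next lemma is well known. For manifolds it goes back to Grove and Petersen \cite{GP}.

\begin{lem}\label{llc lemma}
There is $\kappa=\kappa(n,v)$ such that, for spaces as in Fact \ref{alexandrov fact}(4) and $r\leq1/\kappa$, the ball $B(x,r)$ is contractible in $B(x,\kappa r)$.
\end{lem}
\begin{proof}
Otherwise there are balls $B(x_j,r_j)$ with $jr_j\leq1$ which are not contractible in $B(x_j,jr_j)$. Rescale so that $jr_j=1$ and pass to a non-collapsed pointed limit. By Fact \ref{alexandrov fact}(5), a small conical neighbourhood of the limit point embeds in $B(x_j,1)$ for large $j$, and its image contains a ball about $x_j$ of fixed radius. This ball contains $B(x_j,1/j)$ for large $j$, a contradiction.
\end{proof}

\subsection{Homology manifolds}

An Alexandrov homology manifold has no boundary. Since $X\setminus X^{\ast}$ has dimension at most $n-2$, extension by zero gives an isomorphism $H_c^n(X^{\ast})\to H^n(X)$ with any constant coefficients. In particular, $X^{\ast}$ is orientable exactly when $H^n(X;\R)\neq0$.

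\begin{nota}
Let $\M(n,v)$ be the class of compact oriented $n$-dimensional Alexandrov homology manifolds of curvature at least $-1$ whose unit balls have volume at least $v$. Constants $C$ depend only on $n$, $v$ and their subscripts.
\end{nota}

If $X\in\M(n,v)$, then all $\eps^{-1}X$, $\eps\leq1$, belong to one class $\M(n,v')$. Poincar\'e duality holds in the following form \cite[Chapter V]{Bredon}.

\begin{fact}\label{duality fact}
If $X\in\M(n,v)$ and $U\subset X$ is open, then $H_c^p(U;\R)\cong H_{n-p}(U;\R)$, naturally with respect to inclusions.
\end{fact}

\begin{lem}\label{examples lemma}
A compact Alexandrov space is admissible if it is a homology manifold or if $n\leq4$. The space $X$ in Theorem \ref{continuity thm} is a homology manifold.
\end{lem}
\begin{proof}
In a homology manifold, a conical neighbourhood $U$ has $H_c^n(U;\R)=\R$, so $U\cap X^{\ast}$ is orientable. Thus $\hat X\to X$ is unramified, and $\hat X$ is a homology manifold.

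Let $n\leq4$. A space of directions of $\hat X$ is closed, orientable, of curvature at least $1$ and of dimension at most $3$. In dimensions $1$ and $2$, such a space is a sphere. In dimension $3$, its own spaces of directions are therefore spheres. It is then an orientable manifold with finite fundamental group, hence a real homology sphere. The claim now follows from Fact \ref{alexandrov fact}(5), and so does the last assertion.
\end{proof}

\subsection{Differential forms}

On Lipschitz forms, $d$ is the distributional derivative in the charts of $X^{\ast}$, so it is well defined and closable \cite{Teleman,Lott18}. Lipschitz forms are dense in $L_2(X,\Lambda)$. As for every Hilbert complex \cite{BL}, $D$ is self-adjoint on $\dom d\cap\dom d^{\ast}$, and $\|D\omega\|^2=\|d\omega\|^2+\|d^{\ast}\omega\|^2$. A Lipschitz function $f$ preserves $\dom d$ and $\dom d^{\ast}$, and $[D,M_f]=e(df)-e(df)^{\ast}$.

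\begin{lem}\label{stokes lemma}
If $X\in\M(n,v)$ and $\eta$ is a Lipschitz $(n-1)$-form, then $\int_Xd\eta=0$.
\end{lem}
\begin{proof}
Cover $X\setminus X^{\ast}$ by finitely many balls $B_i$ of radii $r_i$ with $\sum r_i^{n-1}$ small. Let $\chi=\min_i\min\{1,\mathrm{dist}(\cdot,B_i)/r_i\}$. Stokes' theorem on the Lipschitz manifold $X^{\ast}$ gives $\int d(\chi\eta)=0$. Both $\int|d\chi|$ and $\Vol\{\chi\neq1\}$ are at most $C\sum r_i^{n-1}$, and $\eta$ and $d\eta$ are bounded.
\end{proof}

For $X\in\M(n,v)$ and square integrable forms $\omega,\theta$ of degrees $k-1,k$, we write $\bar d\omega=\theta$ if
\begin{equation}\label{weak d eq}
\int_X\theta\wedge\eta=(-1)^k\int_X\omega\wedge d\eta\quad\mbox{for all Lipschitz forms }\eta\mbox{ of degree }n-k.
\end{equation}
Lemma \ref{stokes lemma} gives $d\subset\bar d$. By definition, $d^{\ast}=\pm\star\bar d\,\star$, where $\star$ is the Hodge star.

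\begin{defi}
A basic function is a function $F(\rho_{a_1},\dots,\rho_{a_m})$ with $F\in C_c^{\infty}(\R^m)$. A basic form is an element of the algebra generated by basic functions and their differentials.
\end{defi}

On $\R^n$, the coordinates are affine combinations of the functions $\rho_a^2$. Hence all smooth compactly supported forms on $\R^n$ are basic.

\subsection{Whitney forms}

Let $X\in\M(n,v)$. A $p$-tuple is a sequence $\sigma=(x_0,\dots,x_p)$ of points of $X$. It is $s$-small if its diameter is at most $s$. Set $\partial\sigma=\sum(-1)^i(x_0,\dots,\widehat{x_i},\dots,x_p)$. Let $C^p(s)$ be the space of scalar functions on $s$-small $p$-tuples, with coboundary $\delta c=c\circ\partial$. A cochain is supported in $B$ if it vanishes on tuples not contained in $B$. As $s\to0$, the direct limit of these complexes computes the Alexander--Spanier cohomology of $X$.

Let $\phi=(\phi_a)$ be a Lipschitz partition of unity, indexed by finitely many points $a$, with $\phi_a=0$ outside $B(a,s/2)$. For $c\in C^p(s)$, set
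\[W_{\phi}c=\sum c(a_0,\dots,a_p)\,\phi_{a_0}\,d\phi_{a_1}\wedge\dots\wedge d\phi_{a_p}.\]
Since $d\phi_a=0$ almost everywhere on $\{\phi_a=0\}$, only $s$-small tuples contribute. The identities $\sum\phi_a=1$ and $\sum d\phi_a=0$ give $dW_{\phi}=W_{\phi}\delta$.

Given a second such partition $\psi$, form the Whitney form of $t\phi+(1-t)\psi$ on $X\times[0,1]$, contract it with $\partial_t$ and integrate in $t$. The result is a Lipschitz $(p-1)$-form $Hc$, and
\begin{equation}\label{prism eq}
W_{\phi}-W_{\psi}=dH+H\delta.
\end{equation}

\begin{nota}
Fix $\zeta\in C_c^{\infty}((-2,2))$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $[-1,1]$. For $r>0$, let $N_r$ be a maximal $r$-separated set, and let $\phi_a=\zeta(\rho_a/r)/\sum_{b\in N_r}\zeta(\rho_b/r)$ for $a\in N_r$. Let $W_r$ be the corresponding Whitney map. Let $H_r$ be the homotopy \eqref{prism eq} for $W_r-W_{r/2}$.
\end{nota}

The forms $W_rc$ are basic. For small $r$ and $c\in C^p(4r)$, the volume bounds give
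\begin{equation}\label{whitney bound eq}
|W_rc|(x)+r^{-1}|H_rc|(x)\leq Cr^{-p}\sup\{|c(\sigma)|:\sigma\subset B(x,2r)\}.
\end{equation}
For a cocycle $c\in C^n(s)$, set $I(c)=\int_XW_{\phi}c$. By \eqref{prism eq} and Lemma \ref{stokes lemma}, this number depends only on the class of $c$ in $H^n(X)$.

The following lemma contains all the topology we need. It is proved in Appendix \ref{appendix section}.

\begin{lem}\label{filling lemma}
There are constants $A=A(n,v)$ and $C_L$, $L\geq1$, such that the following holds for $X\in\M(n,v)$, $x\in X$ and $r\leq1/C_L$.
\begin{enumerate}
\item There is a cocycle $c\in C^n(r)$, supported in $B(x,Ar)$, with $I(c)=1$ and $\|c\|_{\infty}\leq C$.
\item Let $0\leq p\leq n$, and let $c\in C^p(Ar)$ be a bounded cocycle supported in $B(x,Lr)$. If $p=n$, assume that $I(c)=0$. Then there is $b\in C^{p-1}(r)$, supported in $B(x,C_Lr)$, with $\delta b=c$ on $r$-small tuples and $\|b\|_{\infty}\leq C_L\|c\|_{\infty}$. For $p=0$, this means that $c=0$.
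\end{enumerate}
\end{lem}

\section{Homotopy formula}\label{homotopy section}

In this section $X\in\M(n,v)$ and $0<r\leq r_0$, where $r_0=r_0(n,v)$ is small.

\begin{thm}\label{homotopy thm}
We have $\bar d=d$, and basic forms are a core for $d$. There are linear maps $P_r:L_2(X,\Lambda^k)\to C^k(10r)$ and operators $K_r$ of degree $-1$ with the following properties.
\begin{enumerate}
\item $P_rd=\delta P_r$ on $\dom d$, and $|P_r\omega(\sigma)|\leq Cr^{k-n}\int_{B(x_0,Cr)}|\omega|$.
\item $\|K_r\|\leq Cr$, and $K_r$ enlarges supports by at most $Cr$.
\item $K_r$ preserves $\dom d$ and, with $R_r=W_rP_r$,
\begin{equation}\label{homotopy eq}
\omega=R_r\omega+dK_r\omega+K_rd\omega,\quad\omega\in\dom d.
\end{equation}
\end{enumerate}
\end{thm}

The proof has three steps. We construct Poincar\'e duals of small tuples, compare consecutive scales, and identify the limit of $R_r$ as $r\to0$.

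We regard a cochain $c$ of degree $n-k$ as a chain of degree $k$, with boundary $\partial'c=(-1)^k\delta c$. Let $s_k=10A^{n+1-k}r$.

\begin{lem}\label{dual lemma}
To every $10r$-small $k$-tuple $\sigma$ one can assign $\Psi_r\sigma\in C^{n-k}(s_k)$, and to every $5r$-small one $\Xi_r\sigma\in C^{n-k-1}(s_{k+1}/2)$, so that
\[I(\Psi_r(x))=1,\quad\partial'\Psi_r=\Psi_r\partial,\quad\Psi_r-\Psi_{r/2}=\partial'\Xi_r+\Xi_r\partial.\]
These cochains are bounded by $C$ and supported in $B(x_0,Cr)$. Cochains of negative degree are zero, and the equalities hold wherever all terms are defined.
\end{lem}
\begin{proof}
Define $\Psi_r(x)$ by Lemma \ref{filling lemma}(1) at scale $s_0$. Suppose that $\Psi_r$ is defined on $(k-1)$-tuples, where $1\leq k\leq n+1$. Then $\Psi_r\partial\sigma$ is a cocycle at scale $s_{k-1}=As_k$, bounded by $C$ and supported in $B(x_0,Cr)$. For $k=1$, its integral $I$ is zero. Lemma \ref{filling lemma}(2) provides $\Psi_r\sigma$. For $k=n+1$, it gives $\Psi_r\partial\sigma=0$, as required.

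Construct $\Xi_r$ by the same induction, applying Lemma \ref{filling lemma}(2) to the cocycle $\Psi_r\sigma-\Psi_{r/2}\sigma-\Xi_r\partial\sigma$ at scale $s_k/2$. For $k=0$, its integral is again zero.
\end{proof}

For a $k$-form $\omega$ and a cochain $c$ of degree $n-k$, set $(c,\omega)_r=\int_X\omega\wedge W_rc$. Define
\[P_r\omega(\sigma)=(\Psi_r\sigma,\omega)_r.\]
By \eqref{weak d eq}, we have $(c,\bar d\omega)_r=(\partial'c,\omega)_r$. Hence $P_r\bar d=\delta P_r$ and $R_r\bar d=dR_r$. The bound in Theorem \ref{homotopy thm}(1) follows from \eqref{whitney bound eq}. By the same inequality, $R_r$ has an integral kernel bounded by $Cr^{-n}$ and supported in $\{|xy|\leq Cr\}$. The Schur test gives
\begin{equation}\label{commutator eq}
\|R_r\|\leq C,\quad\|[R_r,M_f]\|\leq Cr\,\mathrm{Lip}(f).
\end{equation}

\begin{lem}\label{two scales lemma}
There is an operator $G_r$, taking values in Lipschitz forms, such that $R_r-R_{r/2}=dG_r+G_r\bar d$ on $\dom\bar d$. Its kernel is bounded by $Cr^{1-n}$ and supported in $\{|xy|\leq Cr\}$.
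\end{lem}
\begin{proof}
For a $(k+1)$-form $\theta$ and a cochain $c$ of degree $n-k$, set $h(c,\theta)=(-1)^{k+1}\int\theta\wedge H_rc$. By \eqref{prism eq} and \eqref{weak d eq},
\[(c,\omega)_r-(c,\omega)_{r/2}=h(c,\bar d\omega)+h(\partial'c,\omega).\]
For a $5r$-small $k$-tuple $\sigma$, define
\[Q\theta(\sigma)=h(\Psi_r\sigma,\theta)+(\Xi_r\sigma,\theta)_{r/2}.\]
The last two displays and Lemma \ref{dual lemma} give $P_r-P_{r/2}=\delta Q+Q\bar d$. Now write
\[R_r-R_{r/2}=(W_r-W_{r/2})P_r+W_{r/2}(P_r-P_{r/2}).\]
The identity follows with $G_r=H_rP_r+W_{r/2}Q$. By \eqref{whitney bound eq}, we have $|Q\theta(\sigma)|\leq Cr^{k+1-n}\int_{B(x_0,Cr)}|\theta|$. A second use of \eqref{whitney bound eq} gives the kernel bound.
\end{proof}

\begin{lem}\label{identity lemma}
As $r\to0$, the operators $R_r$ tend weakly to the identity.
\end{lem}
\begin{proof}
By \eqref{commutator eq}, it is enough to consider Lipschitz forms. We argue by induction on the degree. Since $I(\Psi_r(x))=1$, we have $R_r1=1$. Thus $R_rf\to f$ for Lipschitz functions, again by \eqref{commutator eq}.

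Let $\omega=f\,d\eta$, where $\eta$ is a Lipschitz form. By induction, $R_r\eta\to\eta$ weakly. The forms $dR_r\eta=R_rd\eta$ are bounded in $L_2$ and $d$ is closed, so they tend weakly to $d\eta$. Finally, $\|R_r\omega-fR_rd\eta\|\to0$ by \eqref{commutator eq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{homotopy thm}]
Let $\omega\in\dom\bar d$. The forms $R_r\omega$ are basic, and $(R_r\omega,dR_r\omega)\to(\omega,\bar d\omega)$ weakly. The weak and norm closures of a subspace coincide. Hence $\bar d=d$, and basic forms are a core.

The Schur test gives $\|G_r\|\leq Cr$. Thus $K_r=-\sum_{m\geq0}G_{2^{-m}r}$ converges in norm and satisfies (2). Sum the identities of Lemma \ref{two scales lemma} over the scales $2^{-m}r$ and pass to the weak limit. Lemma \ref{identity lemma} and the closedness of $d$ give (3).
\end{proof}

\section{Proof of Theorem \ref{hodge thm}}\label{hodge section}

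Let $X\in\M(n,v)$. Pairing \eqref{homotopy eq} with $\omega\in\dom D$, we obtain
\begin{equation}\label{nash eq}
\|\omega\|^2\leq|\langle R_r\omega,\omega\rangle|+Cr\|\omega\|\,\|D\omega\|,\quad0<r\leq r_0.
\end{equation}

\begin{lem}\label{singular values lemma}
Let $X\in\M(n,v)$, $L\geq1$ and $m\geq1$. If $\chi$ is the indicator of a ball $B(x,L)$, then
\[\mu\big(k,M_{\chi}(D+i)^{-m}\big)\leq C_{L,m}(k+1)^{-m/n}.\]
\end{lem}
\begin{proof}
Let $S=(D+i)^{-1}$. Choose a $1$-Lipschitz function $0\leq f\leq1$ which equals $1$ on $B(x,L)$ and vanishes outside $B(x,L+1)$. The operator $R_rM_fS$ has rank at most $C_Lr^{-n}$. For $u$ in its kernel, \eqref{nash eq} with $\omega=fSu$ gives $\|fSu\|\leq Cr\|u\|$. This proves the case $m=1$.

Since $M_fS=SM_f+S[D,M_f]S$, we have
\[M_{\chi}S^m=M_{\chi}S\cdot\big(M_fS^{m-1}+[D,M_f]S^{m-1}S\big).\]
Both $M_f$ and $[D,M_f]$ are bounded multiplication operators vanishing outside $B(x,L+1)$. The claim follows by induction from $\mu(k+l,T_1T_2)\leq\mu(k,T_1)\mu(l,T_2)$.
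\end{proof}

\begin{lem}\label{quotient lemma}
Up to a constant factor in the norm, pull-back identifies the complex $(L_2(X,\Lambda),d)$ with the $\Gamma$-invariant part of $(L_2(\hat X,\Lambda),d)$.
\end{lem}
\begin{proof}
We treat the two involutions separately. Almost every point has an evenly covered neighbourhood, so the assertion about $L_2$-spaces is clear. Lipschitz forms pull back to invariant Lipschitz forms. By averaging, the latter are a core for the invariant part of $d$. It remains to approximate them by pull-backs in the graph norm.

On a double, an invariant Lipschitz form is the pull-back of its restriction to one half. For the orientation cover, the ramification locus is compact and consists of non-manifold points. It can therefore be covered by balls with $\sum r_i^{n-2}$ arbitrarily small. The cut-off from Lemma \ref{stokes lemma} then has $\int|d\chi|^2$ arbitrarily small. Hence we may assume that the form vanishes near the ramification locus. Such a form descends, by a partition of unity.
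\end{proof}

\begin{proof}[Proof of Theorem \ref{hodge thm}]
By Lemma \ref{quotient lemma} and the equality $H^p(\hat X;\mathbb{C})^{\Gamma}=H^p(X;\mathbb{C})$, it suffices to treat $X\in\M(n,v)$, with an isomorphism natural under isometries. The resolvent is compact by Lemma \ref{singular values lemma}. Hence $\ker\Delta_p$ is isomorphic to the cohomology of the complex $(\dom d,d)$.

Germs of elements of $\dom d$ form a complex of sheaves. These are fine, being modules over Lipschitz functions. We show that they resolve the constant sheaf, which will complete the proof.

Let $\omega\in\dom d$ be a $p$-form with $d\omega=0$ near $x$. For small $r$, \eqref{homotopy eq} gives $\omega=W_rP_r\omega+dK_r\omega$ on $B(x,r)$. On this ball, $W_r$ involves only tuples from $N_r\cap B(x,3r)$. The cochain $P_r\omega$ is a cocycle on the full simplex spanned by this set. It is therefore constant if $p=0$, and a coboundary if $p>0$. Accordingly, $\omega$ is constant or exact near $x$.
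\end{proof}

\section{Behaviour of $D$ under Gromov--Hausdorff limits}\label{limit section}

Let $X_j\in\M(n,v)$, and suppose that $(X_j,x_j)\to(X,x)$ in the pointed sense. We assume that $X$ is either compact or equal to $\R^n$. In the first case, Theorem \ref{homotopy thm} applies to $X$ by Fact \ref{alexandrov fact}(5). In both cases, basic forms are a core for $d$ on $X$, and $d^{\ast}=\pm\star d\,\star$.

A \emph{lift} $\alpha_j$ of a basic form $\alpha$ is obtained by replacing each point $a$ in an expression for $\alpha$ by points $a_j\in X_j$ converging to $a$. Lifts are uniformly bounded and are supported in balls about $x_j$ of fixed radius. Lifting is compatible with $d$ and with wedge products.

\begin{thm}\label{limit thm}
There are degree-preserving unitaries $U_j:L_2(X_j,\Lambda)\to L_2(X,\Lambda)$ such that $U_j\alpha_j\to\alpha$ for every lift of every basic form. Identify the Hilbert spaces by means of $U_j$. After passing to a subsequence and choosing orientations, the following holds.
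\begin{enumerate}
\item The Hodge stars converge strongly.
\item If $\omega_j\in\dom d$ tend weakly to $\omega$ and $d\omega_j$ is bounded, then $\omega\in\dom d$ and $d\omega_j\to d\omega$ weakly. The same is true for $d^{\ast}$.
\item $g(D_j)\to g(D)$ strongly for every bounded continuous $g$.
\item For a basic function $f$, we have $M_{f_j}(D_j+i)^{-1}\to M_f(D+i)^{-1}$ in norm, and $M_{f_j}(D_j+i)^{-n-1}\to M_f(D+i)^{-n-1}$ in trace norm.
\end{enumerate}
\end{thm}

\begin{lem}\label{angle lemma}
Let $a_j\to a$ and $b_j\to b$. For almost every $y\in X$, every sequence $y_j\to y$ and every choice of shortest paths, $\angle a_jy_jb_j\to\angle ayb$.
\end{lem}
\begin{proof}
Take a regular $y\neq a,b$ joined to each of $a,b$ by a unique shortest path. Then the shortest paths converge. Angles are lower semicontinuous, so $\liminf\angle a_jy_jb_j\geq\angle ayb$.

Given $\tau>0$, choose $a'$, joined to $y$ by a unique shortest path, with $\angle aya'>\pi-\tau$. Since $T_yX$ is Euclidean, $\angle a'yb\geq\pi-\angle ayb-\tau$. The three angles between three directions at $y_j$ add up to at most $2\pi$. Applying lower semicontinuity to the two angles involving $a'_j\to a'$, we get $\limsup\angle a_jy_jb_j\leq\angle ayb+2\tau$.
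\end{proof}

The pointwise product $\langle\alpha_j,\beta_j\rangle$ of two lifts is a polynomial in the cosines of such angles, with uniformly convergent coefficients. Thus it converges to $\langle\alpha,\beta\rangle(y)$ along sequences $y_j\to y$, for almost every $y$. These functions are uniformly bounded, and the measures converge weakly. Therefore
\begin{equation}\label{gram eq}
\int_{X_j}\langle\alpha_j,\beta_j\rangle\to\int_X\langle\alpha,\beta\rangle.
\end{equation}
The same argument applies to continuous functions of finitely many such products, multiplied by a basic function.

\begin{lem}\label{orientation lemma}
After passing to a subsequence and choosing orientations, $\int_{X_j}\beta_j\to\int_X\beta$ for every basic $n$-form $\beta$.
\end{lem}
\begin{proof}
Cover $X^{\ast}$ by countably many chart balls $B$ as in Fact \ref{alexandrov fact}(2). For such a ball, let $\theta=d\rho_{a_1}\wedge\dots\wedge d\rho_{a_n}$. On the approximating ball, $|\theta_j|$ is bounded below. Moreover, $\theta_j$ has constant sign with respect to the orientation, because it comes from a chart on a connected set. Pass to a subsequence along which each of these signs is eventually constant.

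Let $f$ be a basic function whose lifts are supported in the approximating balls. Then
\[\int f_j\beta_j=\pm\int f_j\frac{\langle\beta_j,\theta_j\rangle}{|\theta_j|}\to\epsilon_B\int f\beta,\]
where $\epsilon_B=\pm1$ depends only on $B$. Overlapping balls have the same sign, and $X^{\ast}$ is connected. After reversing the orientation of $X$ if necessary, all $\epsilon_B$ equal $1$. Finally, use a partition of unity by such functions on a large compact subset of $X^{\ast}$. The remainder is bounded and is supported in a set of arbitrarily small volume, on $X$ and, for large $j$, on $X_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit thm}]
In each degree, choose an orthonormal basis $(e_k)$ of basic forms, with lifts $e_{k,j}$. By \eqref{gram eq} and the Gram--Schmidt process, there are orthonormal bases $(e'_{k,j})_k$ on $X_j$ with $\|e'_{k,j}-e_{k,j}\|\to0$ for each $k$. Set $U_je'_{k,j}=e_k$. By \eqref{gram eq}, $U_j\alpha_j\to\alpha$ weakly and the norms converge, so the convergence is strong. Consequently, exterior multiplication by $\alpha_j$ converges strongly to exterior multiplication by $\alpha$.

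(1) Lemma \ref{orientation lemma}, applied to $\alpha\wedge\beta$, gives weak convergence of the stars. They are unitary, so they converge strongly.

(2) For $d^{\ast}$, pass to the limit in $\langle d^{\ast}\omega_j,\alpha_j\rangle=\langle\omega_j,d\alpha_j\rangle$ and use that basic forms are a core. The case of $d$ follows by conjugation with the star.

(3) Let $u_j=(D_j\pm i)^{-1}u$. The sequences $u_j$, $du_j$ and $d^{\ast}u_j$ are bounded. By (2), every weak limit point of $u_j$ equals $(D\pm i)^{-1}u$. Since $\|u_j\|^2=|\mathrm{Im}\langle u,u_j\rangle|$, the norms converge as well. Thus the resolvents converge strongly, which implies (3).

(4) Let $S_j=M_{f_j}(D_j+i)^{-1}$ and $S=M_f(D+i)^{-1}$. The operator $S$ is compact, and $S_j\to S$ strongly together with adjoints. To prove norm convergence, it is therefore enough to show that $\omega_j=S_ju_j\to0$ whenever $u_j\to0$ weakly.

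The forms $\omega_j$ tend weakly to zero, are bounded in the graph norm of $D_j$, and are supported in balls of fixed radius. Fix $r$. Then $R_r\omega_j$ is a combination, with bounded coefficients, of boundedly many forms $\phi_{a_0}d\phi_{a_1}\wedge\dots\wedge d\phi_{a_p}$. Every subsequence has a further subsequence along which the relevant points of the nets converge. Along it, these forms are lifts of basic forms, so they converge strongly. Hence $\langle R_r\omega_j,\omega_j\rangle\to0$. Now \eqref{nash eq} gives $\limsup\|\omega_j\|^2=O(r)$, and $r$ is arbitrary.

Since $S$ is compact, (3) also gives $S_j(D_j+i)^{-n}\to S(D+i)^{-n}$ in norm. By Lemma \ref{singular values lemma}, the singular values of these operators are $O((k+1)^{-1-1/n})$, uniformly in $j$. This gives convergence in trace norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{continuity thm}]
For large $j$, the spaces $X_j$ are homeomorphic to $X$, and their unit balls have volume bounded below. It suffices to prove convergence along a subsequence of every subsequence.

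Suppose that $X$ is orientable. Theorem \ref{limit thm}(4) with $f=1$ shows that $(1+\Delta_j)^{-1}\to(1+\Delta)^{-1}$ in norm. The unitaries $U_j$ preserve degrees, so the eigenvalues converge in each degree.

Otherwise, let $\gamma_j$ be the deck transformation of the unramified cover $\hat X_j$. A path from $y$ to $\gamma_jy$ projects to a non-contractible loop. By Lemma \ref{llc lemma}, its length is at least $1/\kappa$. Along a subsequence, $(\hat X_j,\gamma_j)$ therefore converges to a space $Y$ with a free isometric involution $\gamma$, and $Y/\gamma=X$. As in Lemma \ref{quotient lemma}, the complex of $X$ is the invariant part of the complex of $Y$. Pull-back by $\gamma_j$ takes lifts of $\alpha$ to lifts of $\gamma^{\ast}\alpha$. Hence the projections onto invariant forms converge strongly. Their products with the compact, norm convergent resolvents converge in norm, which proves the claim.
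\end{proof}

\section{Principal symbol on Alexandrov spaces}\label{symbol section}

\subsection{The symbol at a regular point}

Let $X\in\M(n,v)$. Multiplication of $p$-forms by $\eps^{n/2-p}$ identifies $L_2(X,\Lambda)$ with $L_2(\eps^{-1}X,\Lambda)$. Under this identification, $\eps D$ becomes the operator $D$ of $\eps^{-1}X$, and $e(df)$ becomes $e(d(f/\eps))$.

If $x$ is regular and $\eps_j\to0$, then $(\eps_j^{-1}X,x)\to T_xX\cong\R^n$. We use the identifications and subsequences of Theorem \ref{limit thm}. On $T_xX$, the operator $D$ is the Fourier multiplier with symbol $\cl(\xi)$.

\begin{lem}\label{blowup lemma}
Let $T$ be a $\ast$-polynomial in the generators of $\Pi_X$, and let $\sigma(x,\xi)$ be the same polynomial in their prescribed symbols. For almost every $x$, the operators $T_{\eps_j}$ converge strongly to the Fourier multiplier with symbol $\sigma(x,\cdot)$.
\end{lem}
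\begin{proof}
The set of generators is closed under adjoints, so it suffices to consider one generator. For $g(\eps D)$, apply Theorem \ref{limit thm}(3).

Let $f$ be real and Lipschitz. Let $x$ be a point of differentiability of $f$ and a Lebesgue point of $|df|^2$. The functions $f_j=(f-f(x))/\eps_j$ converge locally uniformly to $\ell=d_xf$. Let $\chi$ be a basic function. By Theorem \ref{limit thm}(2), applied to $\chi_jf_j$, we have $\chi_jdf_j\to\chi\,d\ell$ weakly. The norms converge because $x$ is a Lebesgue point, so the convergence is strong. Multiplying by lifts of basic forms, we see that $e(df_j)\to e(d\ell)$ strongly. The adjoints converge strongly by Theorem \ref{limit thm}(1).

In a chart $(y_1,\dots,y_n)$, a general $a$ can be written as $\sum a_{IJ}e(dy_I)e(dy_J)^{\ast}$ with bounded scalar coefficients. At a common Lebesgue point $x$, replacing $a_{IJ}$ by $a_{IJ}(x)$ changes $M_a$ by an operator which tends strongly to zero. Hence $M_a\to a(x)$ strongly.
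\end{proof}

\subsection{Globalisation}

\begin{lem}\label{polynomial trace lemma}
Let $X$ be admissible, and let $T$ and $\sigma$ be as in Lemma \ref{blowup lemma}. Then \eqref{trace eq} holds with $\sigma$ in place of $\sym(T)$.
\end{lem}
\begin{proof}
Lift the generators to $\hat X$. After a fixed rescaling, $\hat X\in\M(n,v)$. By Lemma \ref{quotient lemma}, the trace on $X$ is
\[\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}\Tr\big(\gamma^{\ast}T_{\eps}g(\eps D)\big),\]
where the operators now act on $\hat X$ and $\gamma^{\ast}$ is the pull-back.

Choose $0\leq\psi\in C_c^{\infty}(\R)$ with $\psi(0)>0$ and $\int_{\R^n}\psi(|t|)dt=1$. Set
\[\psi_{x,\eps}=\psi(\rho_x/\eps),\quad m_{\eps}=\eps^{-n}\int_{\hat X}\psi_{x,\eps}\,dx.\]
The functions $m_{\eps}$ are uniformly bounded above and below. Write $g(t)=g_0(t)(t-i)^{-n-1}$, with $g_0$ bounded and continuous. Then
\[\eps^n\Tr\big(\gamma^{\ast}T_{\eps}g(\eps D)\big)=\int_{\hat X}\Tr\Big(M_{m_{\eps}}^{-1}\gamma^{\ast}T_{\eps}g_0(\eps D)\cdot(\eps D-i)^{-n-1}M_{\psi_{x,\eps}}\Big)dx.\]
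By Lemma \ref{singular values lemma}, applied to $\eps^{-1}\hat X$, the integrand is uniformly bounded.

We compute its limit at almost every $x$, along the subsequences fixed above. By Theorem \ref{limit thm}(4), the last two factors together converge in trace norm to $(D-i)^{-n-1}M_{\psi(|\cdot|)}$ on $\R^n$. By convergence of the measures, $m_{\eps}\to1$ uniformly on rescaled balls.

Let $\gamma=1$. By Lemma \ref{blowup lemma} and Theorem \ref{limit thm}(3), the remaining factors converge strongly. The integrand tends to the trace of the product of a Fourier multiplier and $M_{\psi(|\cdot|)}$, namely
\[(2\pi)^{-n}\int_{T_x^{\ast}\hat X}\tr\big(\sigma(x,\xi)g(\cl(\xi))\big)d\xi.\]
This value does not depend on the subsequence.

Let $\gamma\neq1$. Then $\gamma x\neq x$ for almost every $x$. At such a point, $\gamma^{\ast}\to0$ weakly, because the supports of lifts are eventually disjoint from their images. The factors on either side of $\gamma^{\ast}$ converge strongly together with their adjoints, so the integrand tends to zero.

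Dominated convergence completes the proof, since integration over $T^{\ast}\hat X$ gives $|\Gamma|$ times the integral over $T^{\ast}X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{symbol thm}]
Let $T$ be a $\ast$-polynomial in the generators, with corresponding symbol $\sigma$. Apply Lemma \ref{polynomial trace lemma} to $(T^{\ast}T)^m$ and to $1$, with $g(t)=e^{-t^2}$. Since $\cl(\xi)^2=|\xi|^2$, we obtain
\[\int_{T^{\ast}X}\tr\big((\sigma^{\ast}\sigma)^m\big)e^{-|\xi|^2}\leq\|T\|^{2m}\int_{T^{\ast}X}2^ne^{-|\xi|^2}.\]
Letting $m\to\infty$ gives $\|\sigma\|_{\infty}\leq\|T\|$. Hence $T\mapsto\sigma$ is well defined, and it extends uniquely to a $\ast$-homomorphism on $\Pi_X$.

By the same lemma, $\eps^n\|g(\eps D)\|_1$ is bounded. Thus both sides of \eqref{trace eq} are continuous in $T$, uniformly in $\eps$, and the formula extends to all of $\Pi_X$.
\end{proof}

\section{Proof of Weyl's law and Connes Trace Theorem}\label{weyl section}

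\begin{proof}[Proof of Theorem \ref{weyl thm}]
Let $(e_k)$ be an orthonormal eigenbasis of $\Delta$, with eigenvalues $\lambda_0\leq\lambda_1\leq\cdots$. For $a\geq0$, apply \eqref{trace eq} to $T=M_a$ and to even continuous functions approximating the indicator of $[-1,1]$ from above and below. This gives
\begin{equation}\label{local weyl eq}
\lim_{\lambda\to\infty}\lambda^{-n/2}\sum_{\lambda_k\leq\lambda}\langle M_ae_k,e_k\rangle=w_n\int_X\tr a.
\end{equation}
By linearity, \eqref{local weyl eq} holds for all $a$. Taking for $a$ the projection onto $\Lambda^p$ proves the first assertion.

Let $V=(1+\Delta)^{-n/2}$ and $c=2^nw_n\Vol(X)$. The eigenvalues of $V$ are $(c+o(1))/(k+1)$. Hence $\varphi(V)=c$, which is the second assertion for $a=1$. By linearity, it remains to treat $a=a^{\ast}$ with $\int\tr a=0$.

In this case $x_k=\langle M_ae_k,e_k\rangle$ is a bounded real sequence. Its Ces\`aro means tend to zero, by \eqref{local weyl eq} and the fact that the multiplicity of $\lambda_k$ is $o(k)$. By Fact \ref{klps fact},
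\[\varphi(M_aV)=c\,\varphi(\diag(y)),\quad y_k=\frac{x_k}{k+1}.\]
Let $z_k$ be the average of $y$ over the block $2^m\leq k+1<2^{m+1}$ containing $k$. Summation by parts gives $z_k=o(1/k)$, so $\varphi(\diag(z))=0$.

On each block, $y-z$ has sum zero and entries $O(2^{-m})$. Reorder the block so that all partial sums are $O(2^{-m})$. Let $B\in\mathcal{L}_{1,\infty}$ be the diagonal operator formed by these partial sums. Then $\diag(y-z)=B-UBU^{-1}$, where $U$ permutes each block cyclically. Therefore $\varphi(\diag(y))=0$.
\end{proof}

\appendix

\section{Proof of the filling lemma}\label{appendix section}

Throughout, $X\in\M(n,v)$. A chain is a finite integer combination of tuples.

\begin{lem}\label{integrality lemma}
The functional $I$ takes integer values on integer cocycles. Every ball supports an integer cocycle, defined at some scale, with $I=1$.
\end{lem}
\begin{proof}
The group $H^n(X;\Z)=H_c^n(X^{\ast};\Z)$ is generated by the fundamental classes of arbitrarily small chart balls, and every ball contains a chart ball. Represent such a class by an alternating cocycle $c$. Compute $I(c)$ with a partition of unity which, near the support of $c$, consists of the barycentric coordinates of a fine triangulation of the chart. The integral of $W_{\phi}c$ over an $n$-simplex is then the value of $c$ on that simplex. Hence $I(c)=\pm1$.
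\end{proof}

\begin{lem}\label{subdivision lemma}
There is $A_0=A_0(n,v)\geq1$ with the following property. For each $\tau>0$, there are maps $S$ and $T$ from $1/A_0$-small tuples of degree at most $n+1$ to chains, such that $S\sigma$ consists of $\tau$-small tuples and
\[\partial S=S\partial,\quad1-S=\partial T+T\partial.\]
The points occurring in $\sigma$, $S\sigma$ and $T\sigma$ form a set of diameter at most $A_0\diam\sigma$.
\end{lem}
\begin{proof}
We first construct a chain map $E$ from tuples to singular chains. Send a constant tuple to the constant simplex. For any other $\sigma$, let $E\sigma$ be a filling of the reduced cycle $E\partial\sigma$. By Lemma \ref{llc lemma} and induction on the degree, we can take $E\sigma$ inside $B(x_0,C\diam\sigma)$.

Compose $E$ with the standard chain retraction onto singular simplices of diameter at most $\tau$, which does not enlarge supports \cite[Proposition 2.21]{Hatcher}. Then replace each simplex by the tuple of its vertices. This defines $S$, which is the identity in degree $0$. Set $T=0$ in degree $0$. In higher degrees, let $T\sigma$ be obtained by prepending $x_0$ to every tuple of the cycle $\sigma-S\sigma-T\partial\sigma$.
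\end{proof}

\begin{proof}[Proof of Lemma \ref{filling lemma}]
Set $A=3A_0+2$. Choose $\pi:X\to N_r$ which moves points by at most $r$. The prism
\[J(x_0,\dots,x_k)=\sum_i(-1)^i(\pi x_0,\dots,\pi x_i,x_i,\dots,x_k)\]
satisfies $1-\pi=\partial J+J\partial$. Both $\pi$ and $J$ take $r$-small tuples to combinations of $3r$-small ones. The number of points of $N_r$ in $B(x,Lr)$ is bounded in terms of $L$.

(1) By Lemma \ref{integrality lemma}, there is an integer cocycle $c_0\in C^n(\tau)$, supported in $B(x,r)$, with $I(c_0)=1$. Then $c_1=c_0\circ S$ is an integer cocycle in $C^n(3r)$, supported in $B(x,(A-1)r)$. On sufficiently small tuples, $c_0-c_1=\delta(c_0\circ T)$. Also, $c_1-c_1\circ\pi=\delta(c_1\circ J)$ on $r$-small tuples. Therefore $I(c_1\circ\pi)=1$.

Consider the integer cocycles on $3r$-small $n$-tuples from $N_r$ which are supported in $B(x,(A-1)r)$. They form the kernel of an integer matrix whose size and entries are bounded by $C$. There are only finitely many such matrices, so this lattice has a basis bounded by $C$. The restriction of $c_1$ belongs to the lattice. Hence some basis element $z$ has $I(z\circ\pi)\neq0$. This number is an integer by Lemma \ref{integrality lemma}, so $c=z\circ\pi/I(z\circ\pi)$ has the required properties.

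(2) The cocycle $c$ defines a class in $H_c^p(U)$, where $U=B(x,2Lr)$. Let $U'=B(x,2\kappa Lr)$. For $p<n$, the image of this class in $H_c^p(U')$ is zero by Lemma \ref{llc lemma} and Fact \ref{duality fact}. The same is true for $p=n$. Indeed, $U'$ is connected, so $H_c^n(U')\to H^n(X)$ is an isomorphism of one-dimensional spaces, and $I$ is injective on $H^n(X)$.

For $p=0$, we conclude that $c=0$. For $p>0$, there are $\tau>0$ and a cochain $b_0$, supported in $U'$, with $c=\delta b_0$ on $\tau$-small tuples. By Lemma \ref{subdivision lemma},
\[c=\delta(b_0\circ S+c\circ T)\quad\mbox{on }3r\mbox{-small tuples},\]
and this primitive is supported in a ball $B(x,C_Lr)$.

Now restrict to $N_r$. The equation $\delta b_1=c$ on $3r$-small tuples from $N_r$, with $b_1$ supported in that ball, is a solvable linear system. Its matrix is an integer matrix whose size and entries are bounded in terms of $L$. Since there are finitely many such matrices, there is a solution with $\|b_1\|_{\infty}\leq C_L\|c\|_{\infty}$. The cochain $b=b_1\circ\pi+c\circ J$ satisfies $\delta b=c$ on $r$-small tuples. After enlarging $C_L$, it has the required support and bound.
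\end{proof}

\end{document}
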